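# A Cartan–Helgason theorem for arbitrary highest weights

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $G$ be a connected complex reductive group, $\tau$ an involution of $G$ and $H=G^\tau$. A $\mathfrak g$-module is called *spherical* if it carries a non-zero $\mathfrak h$-invariant linear functional. Fix a Borel subalgebra $\mathfrak b$ with $\mathfrak h+\mathfrak b=\mathfrak g$. Which simple highest weight modules are spherical?

For finite-dimensional modules the answer is the Cartan–Helgason theorem [Hel84, Ch. V]. Krötz and Neeb [KN02] studied the question for unitary highest weight modules. There one has to decide whether the invariant functional of a generalized Verma module vanishes on the maximal submodule. They proved that it does at odd reduction level, and that it does not for many modules of even level.

In this paper we answer the question for all highest weights, provided that $\tau$ is *quasi-split*, i.e., that $\tau(\mathfrak b)$ is opposite to $\mathfrak b$. This covers the Chevalley involution of every $G$, for instance the pairs $(\mathrm{GL}_n,\mathrm O_n)$ and $(\mathrm{Sp}_{2n},\mathrm{GL}_n)$, and also pairs such as $(\mathrm{GL}_{2n},\mathrm{GL}_n\times \mathrm{GL}_n)$. We assume no unitarity, integrality or regularity.

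The answer is given in terms of the Langlands dual group. Write $L(\lambda)$ for the simple module of highest weight $\lambda-\rho$. It can be spherical only if $\tau\lambda=-\lambda$. Such a $\lambda$ determines a flag variety $X$ on the dual side, an involution $\sigma$ of $X$, and a Schubert cell with a $\sigma$-stable normal slice $S$. For the Chevalley involution, $\sigma$ is the action of $\exp(\pi i\lambda)$. The intersections of $S$ with the Schubert varieties of $X$ are called *Kazhdan–Lusztig varieties*.

**Theorem IV.3.** *Suppose that $\tau\lambda=-\lambda$. Then $L(\lambda)$ is spherical if and only if, for every Kazhdan–Lusztig variety $Y\subseteq S$ of positive dimension, the restriction map in intersection cohomology*
$$IH^*(Y)\to IH^*(Y\setminus S^\sigma)$$
*is injective.*

For the Chevalley involution and $\dim Y=1$, this is the evenness condition of Cartan and Helgason. The same condition rules out the even metaplectic representation. Varieties of higher dimension give further obstructions, already for $\mathfrak{gl}_5$ (Example IV.8). The theorem also yields sufficient conditions which involve only a graded nilpotent Lie algebra or Kazhdan–Lusztig polynomials (Corollary IV.6).

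Behind the classification lies a relative version of a theorem of Soergel. By [So90] and [Bac97], the Whittaker coinvariants of a projective object of category $\mathcal O$ are the intersection cohomology of a dual Schubert variety. We show that passing to $\mathfrak h$-coinvariants amounts to taking cohomology with supports in the fixed locus of $\sigma$ (Theorem III.2). The main step compares two occurrences of the same Toda lattice.

The same method classifies all spherical irreducible admissible representations of $G$, viewed as a real group. Here "spherical" means that there is a non-zero $H$-invariant distribution vector. Let $\pi(\lambda,\mu)$ be the representation with Langlands parameter $(\lambda,\mu)$, normalized as in Section V.

**Theorem V.2.** *The representation $\pi(\lambda,\mu)$ is spherical if and only if $\tau\mu=-\mu$, $\lambda-\mu\in(1-\tau)X^*(T)$, and the condition of Theorem IV.3 holds for the Schubert varieties which are stable under the parabolic subgroup defined by $\mu$.*

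For the Chevalley involution and parameters of Arthur type the last condition is automatic. As a special case we obtain:

**Corollary V.4.** *An irreducible unitary representation of $\mathrm{GL}(n,\mathbb C)$ is $\mathrm O(n,\mathbb C)$-spherical if and only if its lowest $\mathrm U(n)$-type has a non-zero $\mathrm O(n)$-fixed vector.*

Spherical representations were studied by means of $\mathcal D$-modules on the flag variety of $G$ itself in [Bi90]. Necessary conditions for complex groups are given in [Gl18]. The dual geometry used here, including the role of generic conormal vectors, comes from [ABV92]. That periods should be governed by fixed points on the dual side is a guiding idea of [BSV24]; see [Di26] for unramified $p$-adic representations. The link between Whittaker vectors and the Toda lattice is due to Kostant.

Our results have two limitations. Involutions which are not quasi-split are not treated. Moreover, the general criterion is a finite computation (Remark IV.4), not a closed formula in $\lambda$.

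## I. Generalities on quasi-split pairs

In this section we fix the notation and introduce the dual involution. Standard facts on category $\mathcal O$ are taken from [Hu08].

### Spherical highest weight modules

Let $B=TN$ be a Borel subgroup with $B\cap\tau(B)=T$. Let $\Delta\supseteq\Delta^+$ be the corresponding roots and $W$ the Weyl group. The involution $\delta:=-\tau$ of $\mathfrak t^*$ preserves $\Delta^+$. Put $\mathfrak a^*:=(\mathfrak t^*)^\delta$. Since $\rho\in\mathfrak a^*$, no coroot vanishes on $\mathfrak a^*$. We call $\tau$ *split* if $\delta=1$. We fix a non-degenerate invariant form on $\mathfrak g$ which is preserved by $\tau$ and extends the Killing form of $[\mathfrak g,\mathfrak g]$.

Let $N(\lambda)$ be the Verma module of highest weight $\lambda-\rho$, with maximal submodule $J(\lambda)$ and simple quotient $L(\lambda)$. As $\mathfrak g=\mathfrak h+\mathfrak b$ and $\mathfrak h\cap\mathfrak b=\mathfrak t^\tau$, we have
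$$N(\lambda)\cong\mathcal U(\mathfrak h)\otimes_{\mathcal U(\mathfrak t^\tau)}\mathbb C_{\lambda-\rho}.\tag{1.1}$$
Hence $N(\lambda)$ is spherical exactly when $\lambda\in\mathfrak a^*$. Its invariant functional $\eta_\lambda$ is then unique up to scalars, and $L(\lambda)$ is spherical if and only if $\eta_\lambda(J(\lambda))=0$ (cf. [KN02, Prop. I.7]).

From now on we fix $\lambda\in\mathfrak a^*$. The indivisible elements of $\{\alpha+\delta\alpha:\alpha\in\Delta\}$ form a reduced root system $\Sigma\subseteq\mathfrak a^*$. Its simple roots are the $\alpha_i+\delta\alpha_i$ with $\alpha_i$ simple, its Weyl group is $W^\delta$, and its root lattice is $\Xi:=(1+\delta)\mathbb Z\Delta$. Let $W_\lambda$ and $W'_\lambda$ be the integral Weyl groups of $\lambda$ for $\Delta$ and $\Sigma$. Put
$$\Omega:=W_\lambda\lambda,\qquad C:=\Omega\cap(\lambda+\Xi).$$

**Lemma I.1.** *We have $C=W'_\lambda\lambda$.*

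**Proof.** Elements of $\mathfrak a^*$ which are conjugate under $W$ are conjugate under $W^\delta$. Moreover $W'_\lambda=\{w\in W^\delta:w\lambda-\lambda\in\Xi\}$, and this group is contained in $W_\lambda=\{w\in W:w\lambda-\lambda\in\mathbb Z\Delta\}$. ∎

### The dual involution

Let $G^\vee$ be the dual group. Its maximal torus $\check T$ has Lie algebra $\mathfrak t^*$, its roots are the coroots $\check\alpha$, and $\delta$ extends to a pinned involution of $G^\vee$. Let $\check{\mathfrak g}(j)$ be the $j$-eigenspace of $\operatorname{ad}\lambda$.

**Definition I.2.** (a) Let $\check G\subseteq G^\vee$ be the connected subgroup with Lie algebra $\bigoplus_{j\in\mathbb Z}\check{\mathfrak g}(j)$, and let $\check B$ be its Borel subgroup given by the positive coroots. The *dual involution* $\sigma$ of $\check G$ acts on $\check{\mathfrak g}(j)$ by $(-1)^j\delta$.

(b) Let $\check P_\nu\subseteq\check G$ be the parabolic subgroup given by the non-negative eigenvalues of $\operatorname{ad}\nu$, and put $X:=\check G/\check P_\lambda$. The $\check T$-fixed points of $X$ are the points $x_\nu$, $\nu\in\Omega$, with stabilizer $\check P_\nu$. We write $O_\nu:=\check Bx_\nu$ and $X_\nu:=\overline{O_\nu}$. Thus $X_\nu$ is a point for dominant $\nu$, and $X_{\lambda_0}=X$ for the antidominant element $\lambda_0\in\Omega$.

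(c) Let $\mathfrak u_\lambda$ be the sum of the root spaces of the positive coroots $\check\alpha$ for which $\langle\lambda,\check\alpha\rangle$ is a positive integer. It is the conormal space of $O_\lambda$ at $x_\lambda$. With $\mathfrak u_\lambda^-$ the opposite subalgebra, put
$$S:=\exp(\mathfrak u_\lambda^-)x_\lambda,\qquad Y_\nu:=S\cap X_\nu .$$

(d) Put $\check K:=(\check G^\sigma)_0$, $A:=(\check T^\delta)_0$ and $Q:=\check Kx_\lambda$. ∎

The torus $A$ has Lie algebra $\mathfrak a^*$ and centralizer $\check T$. It is therefore a maximal torus of $\check K$, and $X^A=X^{\check T}$. Since $\lambda\in\check{\mathfrak k}$, the orbit $Q$ is a flag variety of $\check K$. It is the connected component of $X^\sigma$ through $x_\lambda$.

**Lemma I.3.** *The Weyl group of $\check K$ is $W'_\lambda$. The intersection $Q\cap O_\nu$ is a Schubert cell of $Q$ if $\nu\in C$, and it is empty otherwise.*

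**Proof.** On the root space of a $\delta$-fixed coroot $\check\alpha$, the pinned automorphism acts by $-1$ if $\alpha=\beta+\delta\beta$ for a root $\beta$, and by $1$ otherwise. Let $\gamma=\alpha+\delta\alpha\in\Sigma$. There are three cases.

- If $\delta\alpha=\alpha$, then $\langle\lambda,\check\gamma\rangle=\frac12\langle\lambda,\check\alpha\rangle$. The reflection $s_\gamma$ comes from a root of $\check K$ exactly when $\langle\lambda,\check\alpha\rangle$ is even.
- If $\delta\alpha\perp\alpha$, then $\langle\lambda,\check\gamma\rangle=\langle\lambda,\check\alpha\rangle$. The condition is that $\langle\lambda,\check\alpha\rangle\in\mathbb Z$.
- If $\gamma\in\Delta$, then $\langle\lambda,\check\gamma\rangle=2\langle\lambda,\check\alpha\rangle$. The condition is that $\langle\lambda,\check\alpha\rangle\in\mathbb Z$ or that $\langle\lambda,\check\gamma\rangle$ is odd.

In each case the condition reads $\langle\lambda,\check\gamma\rangle\in\mathbb Z$, which proves the first assertion. By Lemma I.1, $Q$ is the union of the $(\check B\cap\check K)$-orbits of the $x_\nu$, $\nu\in C$. This proves the second. ∎

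For $\nu\in C$ let $c(\nu)$ be the codimension of $Q\cap O_\nu$ in $O_\nu$. If $\tau$ is split, it is the number of $\alpha\in\Delta^+$ for which $\langle\nu,\check\alpha\rangle$ is a negative odd integer.

## II. Coinvariants of projective modules

In this section we deform category $\mathcal O$ along $\mathfrak a^*$ and compute the $\mathfrak h$-coinvariants of the antidominant projective module.

### The deformed category $\mathcal O$

Let $R$ be the completion of $\mathbb C[\mathfrak a^*]$ at $0$, with maximal ideal $\mathfrak m$ and fraction field $\mathbb K$. Let $\xi:\mathfrak t\to R$ be the tautological weight. We write $N_R(\nu)$ for the Verma module over $R$ of highest weight $\nu+\xi-\rho$, and $P_R(\nu)$ for its projective cover in the deformed category $\mathcal O$ (cf. [So90], [Fi08]). The module $P_R(\nu)$ has a Verma flag and reduces modulo $\mathfrak m$ to the projective cover $P(\nu)$ of $L(\nu)$.

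Over $\mathbb K$ the Verma modules with $\nu\in\Omega$ are simple and have distinct central characters. So Verma flags split over $\mathbb K$.

Put $P_0:=P_R(\lambda_0)$ and $\mathbb V:=\operatorname{Hom}(P_0,\cdot)$. Each $N_R(\nu)$, $\nu\in\Omega$, occurs once in a Verma flag of $P_0$. The functor $\mathbb V$ is exact and $\mathbb VN_R(\nu)\cong R$.

All cohomology has complex coefficients, and $A$-equivariant cohomology is completed, so that it is a module over $R$. The intersection complex $IC_\nu$ of $X_\nu$ is normalized to begin in degree $0$.

**Theorem II.1.** (Soergel) *There are compatible isomorphisms*
$$\operatorname{End}(P_0)\cong H_A^*(X),\qquad \mathbb VP_R(\nu)\cong IH^*_A(X_\nu)\quad(\nu\in\Omega).$$
*Over $\mathbb K$, the summand belonging to the Verma module with parameter $\kappa$ corresponds to the summand belonging to the fixed point $x_\kappa$. The equivariant stalks of $IC_\nu$ at the fixed points are free, and $IH^*_A(X_\nu)$ maps onto each of them.*

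**Proof.** For the deformation along $\mathfrak t^*$ and the torus $\check T$ see [So90], and [Fi08] combined with [BM01]. All modules involved are free, so our version follows by base change. ∎

**Lemma II.2.** *Each $P_R(\nu)$, $\nu\in\Omega$, is a direct summand of a projective module $P$ which embeds into some $P_0^{\oplus k}$ such that the cokernel has a Verma flag.*

**Proof.** For large $n$ the weight $\nu_+:=\nu+2n\rho$ is regular and dominant. Then $N_R(\nu_+)$ is projective, and it is the first step of a Verma flag of the antidominant projective of its block. Tensor this inclusion with the finite-dimensional simple module of highest weight $2n\rho$ and project to the block of $\lambda$.

The submodule becomes a projective module $P$ with quotient $N_R(\nu)$, so it contains $P_R(\nu)$ as a summand. The ambient module becomes a projective module whose reduction is also injective, hence a sum of copies of $P_0$. Both operations preserve Verma flags. ∎

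### The functor $\mathbb F$

The algebra $\mathfrak h$ is spanned by $\mathfrak t^\tau$ and the elements $e_\alpha+\tau e_\alpha$, where the $e_\alpha$ are root vectors. The weights $\alpha$ and $-\delta\alpha$ agree modulo $\Xi$. Hence, for a weight module $M$, the space $M/\mathfrak hM$ is graded by cosets of $\Xi$.

**Definition II.3.** We let $\mathbb FM$ be the component of $M/\mathfrak hM$ which belongs to the coset of the highest weight of $N_R(\lambda)$. ∎

The functor $\mathbb F$ commutes with base change. Note that $\eta_\lambda$ vanishes on all weight spaces outside $\lambda-\rho+\Xi$.

**Lemma II.4.** *The functor $\mathbb F$ is exact on modules with Verma flags. We have $\mathbb FN_R(\nu)\cong R$ for $\nu\in C$, and $\mathbb FN_R(\nu)=0$ for $\nu\in\Omega\setminus C$.*

**Proof.** By (1.1), Verma modules are projective among the graded $\mathfrak h\otimes R$-modules on which $\mathfrak t^\tau$ acts semisimply. So the exact sequences in question split over $\mathfrak h\otimes R$. The second assertion also follows from (1.1), since $C\subseteq\mathfrak a^*$. ∎

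### Whittaker vectors and the Toda lattice

Choose root vectors with $(e_\alpha,f_\alpha)=1$, and write $e_i,f_i$ for those of the simple roots. A *Whittaker vector* of a weight module $M$ is an element $\omega$ of the product $\widehat M$ of its weight spaces with $e_i\omega=\omega$ for all $i$.

Let $\psi$ be a character of $\mathfrak n^-$ with $\psi(f_i)\ne0$ for all $i$. We use the theorem that the functor $\mathrm{Wh}$ of $(\mathfrak n^-,\psi)$-coinvariants is exact on $\mathcal O$ ([Ko78], [Bac97]). It has two consequences.

- Projective modules are free over $\mathcal U(\mathfrak n^-)$, so the higher twisted $\mathfrak n^-$-homology vanishes on $\mathcal O$.
- The functor $\mathrm{Wh}$ takes Verma modules to one-dimensional spaces. So it kills the simple modules which are not antidominant, and on each block it is represented by the antidominant projective.

**Lemma II.5.** *The module $P_0$ has a Whittaker vector whose weight components generate $P_0$.*

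**Proof.** For $M\in\mathcal O$ the space $\widehat M$ is the full dual of the contravariant dual of $M$. Its first twisted $\mathfrak n$-cohomology therefore vanishes.

The Verma module $N(\lambda_0)=L(\lambda_0)$ is self-dual and hence has a non-zero Whittaker vector. By the vanishing just noted, this vector lifts successively to all $P_0/\mathfrak m^kP_0$, and thus to $P_0$. The components of the lift generate a submodule which maps onto the unique simple quotient of $P_0$. ∎

Restriction to the fixed points identifies $H_A^*(Q)$ with a subring of $\mathbb K^C$.

**Proposition II.6.** *There is an identification $\mathbb FP_0\otimes_R\mathbb K\cong\mathbb K^C$, compatible with the decomposition into Verma modules, under which $\mathbb FP_0=H_A^*(Q)$.*

**Proof.** Let $\omega$ be as in Lemma II.5. The $R$-span of its weight components is $\mathfrak b$-stable, and $\mathcal U(\mathfrak g)=\mathcal U(\mathfrak h)\mathcal U(\mathfrak b)$. So the images of these components span the free $R$-module $\mathbb FP_0$.

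Over $\mathbb K$ we have $\omega=\sum_{\nu\in\Omega}\omega^\nu$, where $\omega^\nu$ is a non-zero Whittaker vector of the simple Verma module with parameter $\nu$. Let $\omega^\nu_\beta$ be its component of weight $\nu+\xi-\rho-\beta$. Then $\omega^\nu_0\neq0$. For $\nu\in C$ normalize the $\mathfrak h$-invariant functional $\eta$ of this Verma module by $\eta(\omega_0^\nu)=1$, and put $a_\beta(\nu):=\eta(\omega_\beta^\nu)$. Then
$$\mathbb FP_0=\operatorname{span}_R\big\{(a_{\nu-\kappa}(\nu))_{\nu\in C}:\kappa\in\lambda+\Xi\big\}.\tag{2.1}$$

The Casimir operator gives
$$\big(2(\nu+\xi,\beta)-(\beta,\beta)\big)\,\omega^\nu_\beta=2\sum_i f_i\,\omega^\nu_{\beta-\alpha_i}.$$
Write $\tau f_i=-c_ie_{\delta i}$. Then $c_i=-(\tau f_i,f_{\delta i})=c_{\delta i}\ne0$. Invariance under $f_i+\tau f_i$ yields $\eta(f_iv)=c_i\eta(e_{\delta i}v)$. Hence
$$\big(2(\nu+\xi,\beta)-(\beta,\beta)\big)\,a_\beta(\nu)=2\sum_\gamma k_\gamma\,a_{\beta-\gamma}(\nu),\tag{2.2}$$
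where $\gamma$ runs over the simple roots of $\Sigma$ and all $k_\gamma$ are non-zero constants. For $\beta>0$ the factor on the left is non-zero in $\mathbb K$. So (2.2) and $a_0(\nu)=1$ determine all $a_\beta(\nu)$.

Now let $\mathfrak g'$ be the reductive Lie algebra with root system $\Sigma$ whose Cartan subalgebra is dual to $\mathfrak a^*$. Equip it with the invariant form inducing our form on $\mathfrak a^*$. By Lemma I.1, its block through $\lambda$ is indexed by $C$. Let $P'_0$ be the antidominant projective of this block over $R$, and define $\psi$ by $\psi(f_\gamma)=k_\gamma$.

Repeat the preceding argument for $P'_0$, with $(\mathfrak n'^-,\psi)$-coinvariants in place of $\mathfrak h$-coinvariants. The Casimir operator of $\mathfrak g'$ gives exactly the recursion (2.2). Thus $\mathrm{Wh}(P_0')$ is also the lattice (2.1).

Modulo $\mathfrak m$, the module $\mathrm{Wh}(P'_0)$ is cyclic over $\operatorname{End}(P_0')$, because $\mathrm{Wh}$ is represented by $P'_0/\mathfrak mP_0'$. By Nakayama's lemma, (2.1) equals $d\cdot\operatorname{End}(P'_0)$ for some $d\in(\mathbb K^\times)^C$. Theorem II.1 for $\mathfrak g'$ gives
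$$\operatorname{End}(P_0')=R\otimes_{R^{W'_\lambda}}R^{W'_0}\subseteq\mathbb K^C,$$
where $W_0'$ is the stabilizer of $\lambda$ in $W'_\lambda$. By Lemma I.3 this ring is $H_A^*(Q)$. Rescaling by $d$ completes the proof. ∎

## III. The duality theorem

In this section we identify $\mathbb FP_R(\nu)$ with the equivariant cohomology $H^*_{A,Q}(X,IC_\nu)$ with supports in $Q$.

### Support properties

The $!$-restrictions of $IC_\nu$ to the cells have constant cohomology sheaves, concentrated in even degrees. By Lemma I.3, $Q$ meets each cell in an affine space or not at all. So the long exact sequences of the filtration by cells break into short ones. It follows that $H^*_{A,Q}(X,IC_\nu)$ is free over $R$ and maps onto the non-equivariant group $H_Q^*(X,IC_\nu)$. It also maps onto $H^*_{A,Q\cap O_\nu}(O_\nu)$.

For a module $M$ with a Verma flag, let $\Gamma_C\mathbb VM$ be the set of elements of $\mathbb VM$ whose components over $\mathbb K$ vanish outside $C$.

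**Proposition III.1.** *The natural map $H^*_{A,Q}(X,IC_\nu)\to IH_A^*(X_\nu)$ is injective with image $\Gamma_C\mathbb VP_R(\nu)$.*

**Proof.** Over $\mathbb K$ this is the localization theorem. A free $R$-module is the intersection of its localizations at the primes $\mathfrak p$ of height one. So it suffices to show that the map is split injective after localization at each such $\mathfrak p$.

Let $A'\subseteq A$ be the identity component of the common kernel of the characters lying in $\mathfrak p$. It has codimension at most one. Equivariant cohomology of a variety without $A'$-fixed points vanishes after localization at $\mathfrak p$. We may therefore replace $IC_\nu$ by its $!$-restriction to $X^{A'}$.

This restriction maps to the hyperbolic localization of $IC_\nu$ for a generic cocharacter of $A'$. The cone is a direct image from the complement of $X^{A'}$ in the attracting set. So we may also replace the restriction by the hyperbolic localization.

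Each component $X'$ of $X^{A'}$ is a flag variety of the centralizer $L'$ of $A'$ in $\check G$. On $X'$ the hyperbolic localization is a sum of shifted intersection complexes [Br03], and it is equivariant for $\check B\cap L'$. It thus remains to show that
$$H^*_{A,Q\cap Z}(Z,IC_Z)\to IH^*_A(Z)\tag{3.1}$$
is split injective for each Schubert variety $Z\subseteq X'$.

The positive coroots of $L'$ restrict to positive multiples of one linear form on $\mathfrak a^*$. Suppose that $X'$ contains $x_\kappa\ne x_{\kappa'}$ with $\kappa,\kappa'\in C$. Then $\kappa'-\kappa\in\mathfrak a^*$ is orthogonal to the Lie algebra of $A'$, and $(\kappa,\kappa)=(\kappa',\kappa')$. Hence $\kappa'=s_\gamma\kappa$ for the root $\gamma\in\Sigma$ in that direction. Since $\kappa'-\kappa\in\Xi\cap\mathbb C\gamma=\mathbb Z\gamma$, we have $s_\gamma\in W'_\lambda$.

So $Q\cap X'$ is empty, a point, or a projective line. In the last case all positive coroots of $L'$ have one sign on $\kappa$ and the opposite sign on $\kappa'$. The two fixed points then lie in the closed and in the open cell of $X'$.

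Consequently, either $Q\cap Z$ has at most one point, or $Z=X'$ and $Q\cap Z\cong\mathbb P^1$. For a point, (3.1) is dual to the surjection of $IH_A^*(Z)$ onto a stalk. For the line, it is dual to the surjection $H_A^*(X')\to H_A^*(\mathbb P^1)$. In both cases it is split injective. ∎

### Comparison of the two functors

**Theorem III.2.** (Duality Theorem) *There are isomorphisms*
$$\iota:\mathbb FP_R(\nu)\to H^*_{A,Q}(X,IC_\nu)\subseteq\mathbb VP_R(\nu),\qquad\nu\in\Omega.$$
*They are induced by an injective natural transformation $\mathbb F\otimes\mathbb K\to\mathbb V\otimes\mathbb K$ on the modules with Verma flags.*

**Proof.** Over $\mathbb K$ such modules are direct sums of pairwise non-isomorphic simple Verma modules, with multiplicities. Any choice of isomorphisms between the lines $\mathbb FN_R(\kappa)\otimes\mathbb K$ and $\mathbb VN_R(\kappa)\otimes\mathbb K$, $\kappa\in C$, therefore defines an injective natural transformation $\iota$.

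By Proposition III.1 and the Thom isomorphism, $\Gamma_C\mathbb VP_0$ is $H_A^*(Q)$ multiplied by the Euler class of the normal bundle of $Q$. By Proposition II.6 we can make our choice so that $\iota(\mathbb FP_0)=\Gamma_C\mathbb VP_0$.

Let $P\subseteq P_0^{\oplus k}$ be as in Lemma II.2. Both functors turn this inclusion into an inclusion with free cokernel. Hence
$$\mathbb FP=(\mathbb FP\otimes\mathbb K)\cap\mathbb FP_0^{\oplus k},\qquad \Gamma_C\mathbb VP=(\Gamma_C\mathbb VP\otimes\mathbb K)\cap\Gamma_C\mathbb VP_0^{\oplus k}.$$
Thus $\iota(\mathbb FP)=\Gamma_C\mathbb VP$. By naturality the same holds for the summand $P_R(\nu)$. Now apply Proposition III.1. ∎

## IV. The classification

In this section we use the Duality Theorem to decide on which submodules of $N(\lambda)$ the functional $\eta_\lambda$ vanishes.

### The main criterion

**Lemma IV.1.** *The functor $\mathbb V$ identifies $\operatorname{Hom}(P_R(\nu),N_R(\lambda))$ with $\operatorname{Hom}_R(IH^*_A(Y_\nu),R)$.*

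**Proof.** The slice $S$ contracts to $x_\lambda$, so $IH_A^*(Y_\nu)$ is the stalk of $IC_\nu$ at $x_\lambda$. Its dual is therefore a saturated submodule of $\operatorname{Hom}_R(\mathbb VP_R(\nu),R)$.

The free module $\operatorname{Hom}(P_R(\nu),N_R(\lambda))$ maps to $\operatorname{Hom}_R(\mathbb VP_R(\nu),R)$ as well. This map is injective modulo $\mathfrak m$, since every non-zero submodule of $N(\lambda)$ contains $L(\lambda_0)$. So its image is also saturated. By Theorem II.1 the two submodules agree over $\mathbb K$, hence they are equal. ∎

Let
$$r_\nu:IH^*(Y_\nu)\to IH^*(Y_\nu\setminus S^\sigma)$$
denote the restriction map.

**Proposition IV.2.** *For $\nu\in\Omega$ the following assertions are equivalent:*

(1) *$\eta_\lambda\circ f=0$ for all $f\in\operatorname{Hom}(P(\nu),N(\lambda))$.*

(2) *$r_\nu$ is injective.*

**Proof.** The big cell $X^\circ$ around $x_\lambda$ is isomorphic to $O_\lambda\times S$, equivariantly for $A$ and $\sigma$. Under this isomorphism
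$$X_\nu\cap X^\circ=O_\lambda\times Y_\nu,\qquad Q\cap X^\circ=O_\lambda^\sigma\times S^\sigma.$$
Using the Thom isomorphism for $O_\lambda^\sigma\subseteq O_\lambda$, we obtain a map
$$q:H^*_{A,Q}(X,IC_\nu)\to H^*_{A,Q\cap X^\circ}(X^\circ,IC_\nu)\cong H^{*-2c(\lambda)}_{A,S^\sigma}(S,IC_{Y_\nu})\to IH_A^{*-2c(\lambda)}(Y_\nu).$$
Let $\varepsilon\in R\setminus\{0\}$ be the Euler class of the normal space of $O^\sigma_\lambda$ in $O_\lambda$. A class $z$, viewed in $IH^*_A(X_\nu)$, restricts to $\varepsilon\, q(z)$ on $Y_\nu$.

Apply this first to the surjection $P_R(\lambda)\to N_R(\lambda)$. It shows that $\iota$ identifies $\mathbb FN_R(\lambda)$ with $\varepsilon R\subseteq R=\mathbb VN_R(\lambda)$. Now let $f:P_R(\nu)\to N_R(\lambda)$ correspond to the linear form $\varphi$ under Lemma IV.1. By naturality of $\iota$,
$$\mathbb F(f)=\varphi\circ q\tag{4.1}$$
for a suitable generator of $\mathbb FN_R(\lambda)$. The reduction of $\mathbb F(f)$ modulo $\mathfrak m$ is $\eta_\lambda\circ f$, up to a non-zero scalar. Every homomorphism $P(\nu)\to N(\lambda)$ lifts to $R$. So (1) holds if and only if the non-equivariant version $\bar q$ of $q$ vanishes.

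On the other hand, $\ker r_\nu$ is the image of $H^*_{Q\cap X^\circ}(X^\circ,IC_\nu)$ in $IH^*(Y_\nu)$. It remains to show that this is the image of $\bar q$. For this we use weights [Sa90], with $IC_\nu$ pure of weight $0$. Consider the exact sequence
$$H^j_Q(X,IC_\nu)\to H^j_{Q\cap X^\circ}(X^\circ,IC_\nu)\to H^{j+1}_{Q\setminus X^\circ}(X,IC_\nu).$$
Its last term has weights $\ge j+1$. So the part of weight $\leq j$ of the middle term comes from the first term.

The space $IH^i(Y_\nu)$ is pure of weight $i$, being a quotient of $IH^i(X_\nu)$. The Thom isomorphism shifts degree and weight equally. By strictness, the middle term and its part of weight $\le j$ have the same image in $IH^{j-2c(\lambda)}(Y_\nu)$. Hence $\ker r_\nu=\operatorname{im}\bar q$. ∎

**Theorem IV.3.** (Classification Theorem) *Let $\tau$ be quasi-split and $\lambda\in\mathfrak a^*$. The following assertions are equivalent:*

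(1) *$L(\lambda)$ is spherical.*

(2) *$r_\nu$ is injective for all $\nu\in\Omega\setminus\{\lambda\}$.*

(3) *$r_\nu$ is injective in degree $2(c(\nu)-c(\lambda))$ for all $\nu\in C\setminus\{\lambda\}$.*

**Proof.** The module $J(\lambda)$ is the sum of the images of all homomorphisms $P(\nu)\to N(\lambda)$ with $\nu\neq\lambda$. So (1) and (2) are equivalent by Proposition IV.2. Clearly (2) implies (3).

Suppose that (1) fails. Let $\nu-\rho$ be maximal among the weights on which $\eta_\lambda|_{J(\lambda)}$ is non-zero. The sum of the higher weight spaces of $J(\lambda)$ is $\mathfrak b$-stable. It therefore generates a submodule $J'$ on which $\eta_\lambda$ vanishes.

We obtain a map $N(\nu)\to J(\lambda)/J'$ on whose image $\eta_\lambda$ is non-zero. In particular $\nu\in C\setminus\{\lambda\}$. Lift it to $f:P(\nu)\to J(\lambda)$. Then $\eta_\lambda\circ f$ is a non-zero multiple of the pullback of $\eta_\nu$ to $P(\nu)$.

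Choose $z\in H_Q^{2c(\nu)}(X,IC_\nu)$ which restricts to the Thom class of $Q\cap O_\nu$ in $O_\nu$. Formula (4.1), applied at the point $x_\nu\in Q$, shows that the pullback of $\eta_\nu$ is non-zero on $z$. Applied at $x_\lambda$, it then gives $\bar q(z)\ne0$. Thus (3) fails. ∎

**Remark IV.4.** (a) By the proof of Proposition IV.2, $r_\nu$ is injective if and only if $\Gamma_C\,IH^*_A(X_\nu)$ restricts into $\varepsilon\mathfrak m\,IH_A^*(Y_\nu)$. The algorithm of [BM01] computes these modules from the Bruhat graph. So the criterion is a finite problem of linear algebra, whose size is bounded in terms of $W$ alone.

(b) For split $\tau$ the answer depends only on which of the numbers $\langle\lambda,\check\alpha\rangle$ are integers, and on the signs and parities of these integers. ∎

### Some explicit criteria

**Lemma IV.5.** *Let $\check P\supseteq\check B$ be a parabolic subgroup of $\check G$ such that $O_\lambda$ is open in $\check Px_\lambda$. Suppose that some $x\in\mathfrak u_\lambda$ with $\sigma x=-x$ does not lie in the closure of the conormal bundle of any other $\check P$-orbit. Then $r_\nu$ is injective whenever $\nu\ne\lambda$ and $X_\nu$ is $\check P$-stable.*

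**Proof.** Using a $\sigma$-invariant non-degenerate invariant form, define $\ell(\exp(Z)x_\lambda):=(x,Z)$ for $Z\in\mathfrak u^-_\lambda$. This function on $S$ vanishes on $S^\sigma$. Its differential at $x_\lambda$ is the non-degenerate covector $x$.

We may assume that $Y_\nu\neq\emptyset$, so that $n:=\dim Y_\nu>0$. Let $\mathcal L\subseteq Y_\nu$ be the Milnor fibre of $\ell$ at $x_\lambda$. By stratified Morse theory [GM88, Part II, Ch. 6], the cohomology of $IC_{Y_\nu}$ on a small ball relative to $\mathcal L$ is concentrated in degree $n$. Since $IH^j(Y_\nu)=0$ for $j\ge n$, restriction to $\mathcal L$ is injective on $IH^*(Y_\nu)$. It factors through $r_\nu$, because $\mathcal L\cap S^\sigma=\emptyset$. ∎

We use the superscripts "ev" and "odd" for the eigenspaces of $\sigma$ with eigenvalues $1$ and $-1$. For split $\tau$ they are given by the parity of the $\lambda$-degree.

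**Corollary IV.6.** *Each of the following conditions implies that $L(\lambda)$ is spherical:*

(i) *There is an $x\in\mathfrak u_\lambda^{\rm odd}$ with $[x,(\mathfrak t^*\oplus\mathfrak u_\lambda)^{\rm odd}]=\mathfrak u_\lambda^{\rm ev}$.*

(ii) *For every $\nu\in C\setminus\{\lambda\}$, the coefficient of $t^{c(\nu)-c(\lambda)}$ in the Kazhdan–Lusztig polynomial $\sum_j\dim IH^{2j}(Y_\nu)\,t^j$ is zero.*

**Proof.** (i) The hypothesis says that the action map $\check T\exp(\mathfrak u_\lambda)\times\mathfrak u_\lambda^{\rm odd}\to\mathfrak u_\lambda$ is submersive at $(1,x)$. The non-degenerate covectors form a dense open invariant subset of $\mathfrak u_\lambda$, so one of them is odd. Apply Lemma IV.5 with $\check P=\check B$.

(ii) This follows from Theorem IV.3(3). ∎

**Example IV.7.** Let $\tau$ be split.

(a) Let $\lambda$ be regular and dominant. Each simple root $\check\alpha$ of $\check G$ gives a line $Y_{s_\alpha\lambda}$, on which $\sigma$ acts by $(-1)^{\langle\lambda,\check\alpha\rangle}$. If one of these numbers is even, then $r_{s_\alpha\lambda}$ kills $IH^0$. If all are odd, the sum of the simple root vectors satisfies Corollary IV.6(i). So $L(\lambda)$ is spherical exactly when all of them are odd. For integral $\lambda$ this is the Cartan–Helgason theorem.

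(b) The even metaplectic module of $\mathfrak{sp}_{2n}$, $n\geq2$, has $\lambda=(n-\frac12,\dots,\frac32,\frac12)$. Here $\check G$ is of type $D_n$, and one of its simple roots takes the value $\frac32+\frac12=2$. By (a) the module is not spherical, in agreement with [KN02].

(c) Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $\mathfrak g^\vee$ with $h\in\mathfrak t^*$ dominant. For $\lambda=h/2$ the element $x=e$ satisfies Corollary IV.6(i). So $L(h/2)$ is always spherical. ∎

**Example IV.8.** Let $(\mathfrak g,\mathfrak h)=(\mathfrak{gl}_5,\mathfrak{so}_5)$ and $\lambda=(2,2,1,0,0)$. Then $X$ consists of the flags $F_2\subset F_3\subset\mathbb C^5$, the point $x_\lambda$ is the standard flag $E_2\subset E_3$, and $\sigma=\operatorname{diag}(1,1,-1,1,1)$. There are two Kazhdan–Lusztig lines and $\sigma$ acts on both by $-1$. So they give no obstruction.

Consider the Schubert variety defined by $F_2\cap E_2\neq0$ and $F_3+E_3\neq\mathbb C^5$. It has dimension $5$. It is resolved by choosing a line $l\subseteq F_2\cap E_2$ and a hyperplane $D\supseteq F_3+E_3$. The non-trivial fibres are $\mathbb P^1$ in codimension $3$ and $\mathbb P^1\times\mathbb P^1$ over $x_\lambda$. So the resolution is small, and $IH^*(Y)=H^*(\mathbb P^1\times\mathbb P^1)$.

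The fixed locus of $\sigma$ in the resolution of $Y$ has normal bundle
$$\operatorname{Hom}(E_2/l,E_3/E_2)\oplus\operatorname{Hom}(E_3/E_2,D/E_3),$$
whose Euler class is non-zero. Its fundamental class is thus a non-zero element of $IH^4(Y)$ supported on $S^\sigma$. Hence $L(\lambda)$ is not spherical. ∎

## V. The classification for complex symmetric spaces

In this section we regard $G$ as a real group and determine its $H$-spherical irreducible admissible representations.

### Harish-Chandra bimodules

The choice of a $\tau$-stable compact form identifies Harish-Chandra modules for $G$ with Harish-Chandra bimodules. We recall their classification from [BG80, §5].

Order $\mathbb C$ lexicographically by real and imaginary part. Let $\mu\in\mathfrak t^*$ satisfy $\langle\mu,\check\alpha\rangle\ge0$ for all $\alpha\in\Delta^+$. Each $W$-orbit contains exactly one such element. We call $\nu\in\mu+X^*(T)$ *$\mu$-minimal* if $\langle\nu,\check\alpha\rangle\le0$ for all positive roots $\alpha\perp\mu$.

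The irreducible bimodules $\mathcal B(\lambda,\mu)$ with right central character $\mu$ are parametrized by the $\mu$-minimal weights $\lambda$. For such $\lambda$, the module $P(\lambda)$ is a summand of $E\otimes N(\mu)$ for some finite-dimensional $E$. The module
$$M(\lambda,\mu):=\mathcal B(\lambda,\mu)\otimes_{\mathcal U(\mathfrak g)}N(\mu)$$
is the quotient of $P(\lambda)$ by the images of all non-surjective maps $P(\nu)\to P(\lambda)$ with $\mu$-minimal $\nu$.

We write $\pi(\lambda,\mu)$ for the corresponding representation. Its lowest $K$-type has extremal weight $\lambda-\mu$. Comparing tangent spaces shows that $\nu\in\Omega$ is $\mu$-minimal if and only if $X_\nu$ is $\check P_\mu$-stable.

**Lemma V.1.** *If $\pi(\lambda,\mu)$ is spherical, then $\mu\in\mathfrak a^*$. For $\mu\in\mathfrak a^*$, the $H$-invariant distribution vectors of $\pi(\lambda,\mu)$ correspond bijectively to the $\mathfrak h$-invariant functionals on $M(\lambda,\mu)$ which are supported on the weights in $\mu-\rho+(1+\delta)X^*(T)$.*

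**Proof.** Put $\mathcal B=\mathcal B(\lambda,\mu)$ and $\mathcal W=\mathcal B/\mathfrak h\mathcal B$. The right action of $\mathfrak g$ and the adjoint action of $H$ make $\mathcal W$ a $(\mathfrak g,H)$-module with a central character. By automatic continuity ([BaDe88], [BrDe92]), the space of invariant distribution vectors is $\operatorname{Hom}_H(\mathcal W,\mathbb C)$.

The centre of $\mathcal U(\mathfrak g)$ maps to the invariant differential operators on $G/H$ through the restriction
$$\mathbb C[\mathfrak t^*]^W\to\mathbb C[\mathfrak a^*]^{W^\delta}.\tag{5.1}$$
So $\operatorname{Hom}_H(\mathcal W,\mathbb C)=0$ unless $W\mu$ meets $\mathfrak a^*$. In that case $\delta\mu=\mu$ by the uniqueness of $\mu$.

Let $\mu\in\mathfrak a^*$, and let $T^\tau$ act trivially on the highest weight vector of $N(\mu)$. Let $I_\mu$ be the $(\mathfrak g,H)$-module obtained from $N(\mu)^*$ by the Zuckerman functor from $T^\tau$ to $H$. It is the Harish-Chandra module of a spherical principal series representation of the real form with Cartan involution $\tau$.

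Since $\operatorname{Re}\mu$ is dominant, Kostant's theorem applies ([Ko75], [Wa92, §11.3]). It says that the Poisson transform identifies $I_\mu$ with the full $H$-finite joint eigenspace of the invariant differential operators in $\operatorname{Hom}_{\mathfrak h}(\mathcal U(\mathfrak g),\mathbb C)$. The map (5.1) is surjective because $\delta$ is a diagram automorphism [Sp74, §6]. So this is also an eigenspace of the centre. Frobenius reciprocity now gives
$$\operatorname{Hom}_H(\mathcal W,\mathbb C)=\operatorname{Hom}_{\mathfrak g,H}(\mathcal W,I_\mu)=\operatorname{Hom}_{\mathfrak g,T^\tau}(\mathcal W,N(\mu)^*).$$
The last space consists of the $(\mathfrak h,T^\tau)$-invariant functionals on $M(\lambda,\mu)$. The characters of $T$ which are trivial on $T^\tau$ form the lattice $(1+\delta)X^*(T)$. ∎

### The spherical dual

**Theorem V.2.** (Classification for complex groups) *Let $\tau$ be quasi-split. Then $\pi(\lambda,\mu)$ is spherical if and only if the following conditions hold:*

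(i) *$\mu\in\mathfrak a^*$ and $\lambda-\mu\in(1+\delta)X^*(T)$.*

(ii) *$r_\nu$ is injective for all $\mu$-minimal $\nu\in\Omega\setminus\{\lambda\}$.*

**Proof.** We may assume that $\mu\in\mathfrak a^*$. The centralizer $\mathfrak l$ of $\mu$ is a $\tau$-stable standard Levi subalgebra, on which $\tau$ is quasi-split. Let $W_{\mathfrak l}$ be its Weyl group and $\Xi_{\mathfrak l}$ the analogue of $\Xi$. Write $\operatorname{ind}$ for induction from $\mathfrak l+\mathfrak n$. The $\mu$-minimal weights are those which are antidominant for $\mathfrak l$.

Let $P^{\mathfrak l}(\lambda)$ be the projective cover for $\mathfrak l$, and let $\mathfrak r$ be the radical of its endomorphism ring. Put
$$\widetilde M:=\operatorname{ind}\big(P^{\mathfrak l}(\lambda)/\mathfrak rP^{\mathfrak l}(\lambda)\big).$$
This module maps onto $N(\lambda)$ and contains $L(\lambda)$ exactly once as a composition factor.

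*Step 1: $M(\lambda,\mu)$ is a quotient of $\widetilde M$.* The module $N(\mu)$ is induced from an $\mathfrak l$-module which is both projective and injective. Hence $E\otimes N(\mu)$ and its summand $P(\lambda)$ have filtrations whose subquotients are modules $\operatorname{ind}P^{\mathfrak l}(\nu)$ with $\mu$-minimal $\nu$. Each such module has simple top $L(\nu)$ and so is a quotient of $P(\nu)$.

The kernel of $P(\lambda)\to\widetilde M$ is therefore a sum of images of non-surjective maps from such $P(\nu)$. Thus $M(\lambda,\mu)$ is the quotient of $\widetilde M$ by the images of all $P(\nu)$ with $\mu$-minimal $\nu\ne\lambda$.

*Step 2: the functionals on $\widetilde M$.* The $\mathfrak h$-coinvariants of $\widetilde M$ are the $(\mathfrak h\cap\mathfrak l)$-coinvariants of the inducing module. They are graded by cosets of $\Xi_{\mathfrak l}$. A non-zero component must belong to the coset of $\nu-\rho$ for some $\nu\in W_{\mathfrak l}\lambda$.

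Suppose that such a component satisfies the support condition of Lemma V.1. Then $\nu-\mu=(1+\delta)\kappa$ with $\kappa\in X^*(T)$. The orbit $W_{\mathfrak l}\lambda$ is $\delta$-stable, so its antidominant element $\lambda$ lies in $\mathfrak a^*$. Hence $\lambda=w\nu$ with $w\in W_{\mathfrak l}^\delta$, and
$$\lambda-\nu=(1+\delta)(w\kappa-\kappa)\in\Xi_{\mathfrak l}.$$
So (i) is necessary, and only the component belonging to $\lambda$ matters.

By Proposition II.6, applied to $\mathfrak l$, this component is the quotient of $H_A^*(Q)$ by the ideal generated by the maximal ideal of $H_A^*(X)$. Here $X$ and $Q$ are formed for $\mathfrak l$. The restriction $H_A^*(X)\to H^*_A(Q)$ is surjective, by the surjectivity of (5.1) for the stabilizer of $\lambda$ in $W_{\mathfrak l}$. So the component is one-dimensional. The only functionals on $\widetilde M$ satisfying the support condition are therefore the multiples of the pullback of $\eta_\lambda$.

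*Step 3.* By Step 1 and projectivity, this pullback descends to $M(\lambda,\mu)$ if and only if $\eta_\lambda$ vanishes on the images of all $P(\nu)\to N(\lambda)$ with $\mu$-minimal $\nu\neq\lambda$. By Proposition IV.2 this is (ii). ∎

**Corollary V.3.** *Let $\tau$ be split. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $\mathfrak g^\vee$, possibly zero, with $h\in\mathfrak t^*$. Let $a,b\in\mathfrak t^*$ centralize it and satisfy $a-b\in X^*(T)$ and $|\operatorname{Re}\langle a+b,\check\alpha\rangle|<2$ for all $\alpha\in\Delta$. Then the representation with parameter $(a+\frac h2,b+\frac h2)$ is spherical if and only if $a-b\in2X^*(T)$.*

**Proof.** After conjugation by $W$, the pair $(\lambda,\mu)=(a+\frac h2,b+\frac h2)$ is normalized as above. We have to show that condition (ii) of Theorem V.2 holds. The space $\mathfrak u_\lambda$ is the sum of the joint eigenspaces in $\check{\mathfrak g}$ on which both $\lambda$ and $\mu$ are $\geq1$. The element $e$ lies in it and is odd.

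Consider a joint eigenspace of $a$, $b$ and $h$ in $\mathfrak u_\lambda$. The eigenvalue of $a+b+h$ is an integer $\geq2$, and that of $h$ is an integer. So the eigenvalue of $a+b$ is an integer $\le1$, and that of $h$ is at least $1$. By $\mathfrak{sl}_2$-theory this eigenspace lies in $[e,\check{\mathfrak p}_\lambda\cap\check{\mathfrak p}_\mu]$.

Hence the orbit of $e$ under $\check P_\lambda\cap\check P_\mu$ is open in $\mathfrak u_\lambda$ (cf. [ABV92, Ch. 22]). So $e$ is non-degenerate for the $\check P_\mu$-orbits, and Lemma IV.5 applies. ∎

The Langlands parameters of Arthur type are those for which $a+b$ is imaginary.

**Corollary V.4.** *An irreducible unitary representation of $\mathrm{GL}(n,\mathbb C)$ is $\mathrm O(n,\mathbb C)$-spherical if and only if its lowest $\mathrm U(n)$-type has a non-zero $\mathrm O(n)$-fixed vector.*

**Proof.** By [Vo86] the representation is induced from a character of a Levi subgroup. On each block this character is a unitary character times $(\det\cdot\overline{\det})^{s}$ with $-\frac12<s<\frac12$. So the parameter has the form required in Corollary V.3, with $e$ principal in the dual Levi subalgebra. The $\mathrm U(n)$-type of extremal weight $a-b$ has an $\mathrm O(n)$-fixed vector exactly when $a-b\in2\mathbb Z^n$. ∎
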